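\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pbb}{\mathbb P}
\newcommand{\cV}{\mathcal V}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fg}{\mathfrak g}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}

\title{Limits of translates and invariant valuations in arbitrary complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the invariant divisorial valuations of an arbitrary complex
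variety with an action of a connected reductive group~$G$. They are cut out
by one inequality for each spherical root, given either by a canonical
function or by a derivation. For $G$ acting on itself, this classifies the
boundary divisors of all equivariant completions, and produces their marker
germs, in terms of valuations on the flag variety. We deduce a classification
by polyhedral divisors of the normal affine $G$-varieties in any equivariant
birational class. It extends the classification of Altmann and Hausen for
tori and that of Popov for embeddings of $\SL(2)$.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we find all the invariant divisors that can be added to a
variety on which a reductive group acts. In particular, we find the divisors
that can occur in the boundary of an orbit.

Our starting point is the study by Aluffi and Faber \cite{AF} of the limits
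of the translates of a plane curve. These limits are governed by the
projective normal cone (PNC), the exceptional divisor on the graph of the
orbit map. Its components are reached by five types of {\em marker germs,}
which are found in \cite{AF} by a case analysis that the authors do not
expect to be manageable in higher dimension. Each component defines an
invariant valuation of the function field of $\PGL(3)$. One may therefore
forget the curve and ask for all such valuations, for any group and any
action.

We first state the answer for $\PGL(n+1)$. The flag variety of $\C^{n+1}$
has $n$ rulings by lines; along the $i$-th ruling, only the $i$-dimensional
subspace moves. Let $w$ be a divisorial (or trivial) valuation of the flag
variety, and let $\partial_i$ be a vector field along the $i$-th ruling,
regular and nonzero at the generic point of the center of $w$. Set
\[
a_i(w)=\max_h\big(w(h)-w(\partial_ih)\big),
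\]
where $h$ runs over the nonzero rational functions. This is the log
discrepancy of $w$ with respect to the ruling, viewed as a foliation. It is
computed by differentiating a set of local coordinates
(Lemma~\ref{order}).

\begin{theorem}\label{intro}
The boundary divisors of the normal right-equivariant completions of
$\PGL(n+1)$ correspond bijectively, up to birational equivalence, to the
nonzero data $(w;b_1,\dots,b_n)$, taken up to scaling, with $b_i\in\Q$ and
\[
b_i-b_{i-1}\ge a_i(w)\qquad(i=1,\dots,n;\ b_0=0).
\]
The divisor is marked by a germ
$u(t)\cdot\operatorname{diag}(1,t^{b_1},\dots,t^{b_n})$, where $u(t)$ is a
germ of flags inducing $w$. If the divisor dominates a component of the PNC
of a hypersurface in $\Pbb^n$, then all $n$ inequalities are equalities.
\end{theorem}

Thus the exponents of a marker germ are determined by its flags, in every
dimension. The five types of \cite{AF} are placed in this list in
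Example~\ref{five}.

The main theorem (Theorem~\ref{main}) treats an arbitrary $G$-variety $X$,
with no condition on the stabilizers or on the complexity (the codimension of
a general orbit of a Borel subgroup $B$). The flag variety is then replaced
by the rational quotient $X/B$. Besides the inequalities coming from rulings,
just one other kind occurs: certain canonical $B$-eigenfunctions, finite in
number, must have no pole.

Invariant valuations are the basic ingredient in the theory of equivariant
embeddings of Luna and Vust \cite{LV}. That theory has been made explicit for
spherical varieties \cite{LV,BP,Br}, for $\SL(2)$ \cite{LV}, and more
generally in complexity one \cite{T1}. In higher complexity, torus actions
are classified by the polyhedral divisors of Altmann and Hausen \cite{AH},
and Langlois \cite{La} has extended this to actions all of whose orbits are
spherical. The orbit of a general plane curve of degree at least three has
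complexity three, and belongs to none of these classes. In \S\ref{class} we
use the main theorem to classify the normal affine models of an arbitrary
action.

The closest earlier result is due to Knop \cite{K1}. He shows that the
invariant valuations lying over a given divisorial valuation $w$ of $X/B$
form a cone, whose shape is independent of $w$. We use this theorem. What we
determine is the position of each wall of the cone as a function of $w$, and
this is what decides whether a given valuation is invariant. Our first
reductions rest on the local structure theorem \cite{BLV,K2}, which is
applied to invariant valuations in \cite{K1} and \cite[\S6]{KK}. For
spherical varieties, the idea of reading the inequalities from the
infinitesimal action goes back to \cite{BP,Br}.

We do not list the valuations $w$ that occur for a given hypersurface. Also,
as in \cite{LV}, models are classified within a fixed equivariant birational
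class.

The main theorem is stated in \S\ref{prelim}, and proved in \S\ref{reduc}
and \S\ref{walls}. Marker germs and Theorem~\ref{intro} are the subject of
\S\ref{germs}.

\section{Description of the invariant valuations}\label{prelim}

\subsection{Divisors and valuations}
We work over $\C$, and varieties are irreducible. Let $G$ be a connected
reductive group, with Borel subgroup $B=TU$. Choose root vectors
$e_\gamma\in\fg$ with $[e_\gamma,e_{-\gamma}]=\gamma^\vee$. Let $X$ be a
$G$-variety and $K=\C(X)$. A {\em $G$-model} of $K$ is a normal $G$-variety
with function field $K$.

A valuation of a function field is {\em geometric} if it is zero, or a
positive rational multiple of the order along a prime divisor on a normal
model. Restrictions of geometric valuations to subfields are geometric. So
are their extensions to finite extensions, and their monomial extensions,
with rational weights, to purely transcendental extensions. {\em All
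valuations below are geometric,} and take the value $+\infty$ at $0$. Every
nonzero $G$-invariant valuation of $K$ is a multiple of $\ord_D$ for a
$G$-stable prime divisor $D$ on some $G$-model \cite[Prop.~19.8]{T2}.

Let $E\subset K^\times$ be the group of $B$-eigenfunctions and $\Lambda$ the
lattice of their weights. We have an exact sequence
\[
1\to (K^B)^\times\to E\to\Lambda\to 0 .
\]
A {\em graded valuation} is a homomorphism $\varphi:E\to\Q$ whose restriction
$w$ to $K^B$ is a valuation. For fixed $w$, these form an affine space under
$\Hom(\Lambda,\Q)$. We say that $\varphi$ is {\em admissible} if it is the
restriction of a $G$-invariant valuation of $K$. The set of admissible
$\varphi$ lying over $w$ is denoted by $\cV_w$.

\begin{theorem}[Knop \cite{K1}]\label{knop}
There is a linearly independent set $\Sigma\subset\Lambda$ such that
\[
\cV_0=\{\eta\in\Hom(\Lambda,\Q):\la\sigma,\eta\ra\le0
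\text{ for all }\sigma\in\Sigma\}.
\]
For every geometric valuation $w$ of $K^B$, the set $\cV_w$ is a translate
of $\cV_0$.
\end{theorem}

The elements of $\Sigma$ are the {\em spherical roots.} Only the rays they
span will matter.

\subsection{Moving and rigid roots}
Let $\alpha$ be a simple root and $h\in K^B$. Then $e_{-\alpha}h$ is killed
by $e_\beta$ for every simple root $\beta$. Hence it is either zero or an
eigenfunction of weight $-\alpha$. We say that $\alpha$ is {\em moving} if
$e_{-\alpha}K^B\ne0$. Geometrically, this means that the rational map
$X/B\dashrightarrow X/P_\alpha$ has one-dimensional fibers, where $P_\alpha$
is the minimal parabolic subgroup of $\alpha$.

Every moving root is proportional to a spherical root (Lemma~\ref{facets}).
We call the remaining spherical roots {\em rigid.}

\subsection{The main theorem, and the plan of its proof}

\begin{theorem}[Main theorem]\label{main}
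Let $X$ be an arbitrary $G$-variety. For each rigid root $\sigma$ there is an
eigenfunction $\theta_\sigma\in E$, whose weight is a negative multiple of
$\sigma$, such that the following holds. A graded valuation $\varphi$ is the
restriction of a $G$-invariant valuation, necessarily unique, if and only if
\begin{itemize}
\item[(a)] $\varphi(e_{-\alpha}h)\ge\varphi(h)$ for every moving root $\alpha$
and every $h\in K^B$;
\item[(b)] $\varphi(\theta_\sigma)\ge0$ for every rigid root $\sigma$.
\end{itemize}
\end{theorem}

By Lemma~\ref{order}, it suffices to test (a) on local coordinates along the
divisor defining $w$. The functions $\theta_\sigma$ do not depend on $w$:
one may take any element of the explicit set $\Theta_\sigma$ of
\S\ref{discard}. They are unique up to powers and scalars. Indeed, two choices
of the same weight define the same wall of every $\cV_w$, so their ratio has
value $0$ at every $w$ and is constant.

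In \S\ref{reduc} we write the action of $\fg$ in the coordinates of the local
structure theorem. This gives a large system of inequalities equivalent to
admissibility, and Theorem~\ref{knop} lets us keep only those whose weight is
proportional to a spherical root. In \S\ref{walls} we reduce the inequalities
belonging to each root to (a) or (b). For a rigid root we degenerate $X$ to a
family of spherical orbits. For a moving root we solve a second order
differential equation in a finite extension of $K^U$.

\section{Proof of the main theorem: key reductions}\label{reduc}

\subsection{Reduction to the affine case}

\begin{lemma}\label{shift}
Let $V$ be a finite-dimensional $G$-module of sections of a linearized line
bundle, let $0\ne s\in V$, and let $\nu$ be an invariant valuation. Then
$\nu(gs/s)=0$ for all $g\in G$.
\end{lemma}

\begin{proof}
We have $\nu(gs'/s)=\nu(s'/s)+\nu(gs/s)$ for $0\neq s'\in V$. So the finite
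set of values $\nu(s'/s)$ is stable under translation by $\nu(gs/s)$.
\end{proof}

By Sumihiro's theorem, we may replace $X$ with a closed subvariety of a
projective space on which $G$ acts linearly. Let $s_0$ be a $B$-eigenvector
of degree one in its homogeneous coordinate ring. The affine cone is a
$(G\times\C^*)$-variety. Its function field is $K(s_0)$, its eigenfunctions
form the group $E\times s_0^{\Z}$, and its Borel invariants are again $K^B$.

By Lemma~\ref{shift}, the monomial extension of an invariant valuation of $K$
is invariant, whatever value is given to $s_0$. Hence a graded valuation for
the cone is admissible if and only if its restriction to $E$ is admissible.
The cone therefore has the same spherical roots and the same moving roots as
$X$, and its eigenfunctions with weight in $\Lambda\otimes\Q$ lie in $E$.

So it suffices to prove Theorem~\ref{main} for $X=\Spec A$ affine, which we
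assume until the end of \S\ref{walls}. Every element of $E$ is then a
quotient of two elements of $E\cap A$, and $K^U$ is the fraction field of the
finitely generated algebra $A^U$.

\subsection{Coordinates}\label{coord}
Choose $s\in E\cap A$, of weight $\lambda$, such that every coroot orthogonal
to $\lambda$ is orthogonal to $\Lambda$. The product of a set of homogeneous
generators of $A^U$ will do. Let $P=LQ$ be the stabilizer of the line $\C s$,
with Levi subgroup $L\supset T$ and unipotent radical $Q$. Let $\Phi$ be the
set of roots of $Q$, and put
\[
u_\gamma=e_{-\gamma}s/s\qquad(\gamma\in\Phi).
\]

We recall the local structure theorem in the form given in \cite{K2}. The map
$x\mapsto\big(e\mapsto (es/s)(x)\big)$ sends $X_s$, $P$-equivariantly, to the
affine space of linear forms on $\fg$ that restrict to $\lambda$ on
$\operatorname{Lie}P$. Its coordinates are the $u_\gamma$. The group $Q$ acts
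simply transitively on this space, because $\la\lambda,\gamma^\vee\ra\ne0$ for
$\gamma\in\Phi$. Therefore
\[
A_s=R[u_\gamma:\gamma\in\Phi],\qquad R=A_s^Q,
\]
is a polynomial ring over $R$, and $P$ preserves the span of $1$ and the
$u_\gamma$. Moreover, each $\partial/\partial u_\gamma$ is a $\C[u]$-linear
combination of the $e_\delta$, $\delta\in\Phi$. The highest weights of the
$L$-module $R$ lie in $\Lambda$, so $[L,L]$ acts trivially on $R$. Thus
$R=A_s^U$, and $R$ is spanned by elements of $E$.

Let $\pi:K^U[u]\to K^U$ be evaluation at $u=0$. For $\gamma,\delta\in\Phi$ and
$h\in K^U$ define
\[
D_\gamma h=\pi(e_{-\gamma}h),\qquad c_{\gamma\delta}=\pi(e_{-\gamma}u_\delta).
\]
Then $D_\gamma$ is a derivation of $K^U$ that lowers weights by $\gamma$, and
$c_{\gamma\delta}$ has weight $-\gamma-\delta$. We denote by
$\Theta\subset E$ the set of nonzero functions among
\[
c_{\gamma\delta},\qquad D_\gamma h/h\qquad(\gamma,\delta\in\Phi,\ h\in E).
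\]

For a simple root $\alpha\in\Phi$, with $m=\la\lambda,\alpha^\vee\ra$, we have
\begin{equation}\label{simple}
D_\alpha=e_{-\alpha}-\frac{u_\alpha}m\,\alpha^\vee,\qquad
c_{\alpha\alpha}=e_{-\alpha}u_\alpha+\frac{u_\alpha^2}m .
\end{equation}
Indeed, $e_\alpha u_\alpha=m$, and $e_\beta u_\alpha=0$ for the other simple
roots $\beta$. It follows that the right-hand sides give $U$-invariant
functions, so they are unchanged by $\pi$. In particular,
$D_\alpha=e_{-\alpha}$ on $K^B$. A simple root outside $\Phi$ is a root of
$L$, and is not moving.

\subsection{A criterion for admissibility}
Choose $f_1,\dots,f_r\in E$ whose weights form a basis of $\Lambda$. Then
$K^U=K^B(f_1,\dots,f_r)$, and the $f_i$ and $u_\gamma$ are algebraically
independent over $K^B$. So a graded valuation $\varphi$ has a monomial
extension $\nu_\varphi$ to $K$, given by
\[
\nu_\varphi\Big(\sum_{\mu,I}h_{\mu,I}u^I\Big)=\min_{\mu,I}\varphi(h_{\mu,I}),
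\]
where $h_{\mu,I}\in E\cup\{0\}$ has weight $\mu$.

A derivation $D$ is {\em logarithmic} for a valuation $\nu$ if
$\nu(Df)\ge\nu(f)$ for all $f$. By the Leibniz rule, the set of $f\neq0$
satisfying this inequality is a multiplicative group. The logarithmic
derivations form a Lie algebra, and a module over the valuation ring.

\begin{prop}\label{criterion}
A graded valuation $\varphi$ is admissible if and only if
$\varphi(\theta)\ge0$ for all $\theta\in\Theta$. Its only invariant extension
is then $\nu_\varphi$.
\end{prop}

\begin{proof}
Let $\nu$ be an invariant valuation extending $\varphi$. The subspaces
$\{f\in A:\nu(f)\ge k\}$ are $G$-submodules, so every element of $\fg$ is
logarithmic. In particular $\nu(u_\gamma)\ge0$, and hence the
$\partial/\partial u_\gamma$ are logarithmic too.

Let $f=\sum h_Iu^I\in R[u]$. Taylor's formula
\begin{equation}\label{taylor}
h_I=\frac1{I!}\sum_J\frac{(-u)^J}{J!}\,
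\Big(\frac{\partial}{\partial u}\Big)^{I+J}f
\end{equation}
gives $\nu(h_I)\ge\nu(f)$. The weight components of $h_I$ are linear
combinations of its $T$-translates, so they satisfy the same bound. Thus
$\nu_\varphi(f)\ge\nu(f)$. The reverse inequality holds because
$\nu(u_\gamma)\ge0$. So $\nu=\nu_\varphi$. Since neither $e_{-\gamma}$ nor
$\pi$ decreases this valuation, $\varphi\ge0$ on $\Theta$.

Conversely, assume $\varphi\ge0$ on $\Theta$, and let $\nu=\nu_\varphi$. By
\S\ref{coord}, $\nu$ is $P$-invariant. We claim that
\begin{equation}\label{onslice}
\nu(\pi(ef))\ge\nu(f)\qquad(e\in\fg,\ f\in R[u]).
\end{equation}
For $e\in\operatorname{Lie}P$ this follows from $P$-invariance. For
$e=e_{-\gamma}$ with $\gamma\in\Phi$, write
$f=h_0+\sum h_\delta u_\delta+\cdots$, omitting terms of higher degree in $u$.
Then
\[
\pi(e_{-\gamma}f)=D_\gamma h_0+\sum_\delta h_\delta c_{\gamma\delta},
\]
and the hypothesis gives \eqref{onslice}.

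Since $Q$ is transitive on the affine space, the elements $\pi(qf)$, $q\in Q$,
span the same $\C$-vector space as the coefficients of $f$. Hence
$\nu(f)=\min_q\nu(\pi(qf))$. Applying this to $ef$, we get
\[
\nu(ef)=\min_{q\in Q}\nu\big(\pi((\operatorname{Ad}_qe)(qf))\big)
\ge\min_{q\in Q}\nu(qf)=\nu(f).
\]
So the filtration of $A$ defined by $\nu$ is $\fg$-stable. It is therefore
$G$-stable, and $\nu$ is invariant.
\end{proof}

\subsection{Discarding inequalities}\label{discard}
For $\sigma\in\Sigma$, let $\Theta_\sigma$ be the set of elements of $\Theta$
whose weight is a negative multiple of $\sigma$.

\begin{lemma}\label{facets}
The weights of the elements of $\Theta$ span the same convex cone as
$-\Sigma$. Each $\Theta_\sigma$ is nonempty, and each moving root is a
positive multiple of a spherical root. A graded valuation is admissible if
and only if it is nonnegative on every $\Theta_\sigma$.
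\end{lemma}

\begin{proof}
Let $\mathcal T$ be the set of $\beta$ such that $-\beta$ is the weight of an
element of $\Theta$. It is finite, and consists of sums of one or two positive
roots.

Fix $w$ and $\varphi_0\in\cV_w$. Let $m_\beta$ be the minimum of $\varphi_0$
on the elements of $\Theta$ of weight $-\beta$. It exists, because these
values are nonnegative and lie in a cyclic group. By
Proposition~\ref{criterion},
\[
\cV_w=\{\varphi_0+\eta:\la\beta,\eta\ra\le m_\beta
\text{ for all }\beta\in\mathcal T\}.
\]
Taking $w=0$ and $\varphi_0=0$, we see that $\mathcal T$ and $\Sigma$ span the
same cone. Its extremal rays are those of the spherical roots, and each of
them meets $\mathcal T$. A moving root belongs to $\mathcal T$, and it spans
an extremal ray because it is simple.

Finally, a full-dimensional polyhedron is cut out by those of its inequalities
that define facets. By Theorem~\ref{knop}, the facets of $\cV_w$ have the
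spherical roots as outer normals.
\end{proof}

\section{The two types of walls}\label{walls}

\subsection{Rigid roots}
We use a theorem of Alexeev and Brion \cite[Thm.~3.1]{AB}: the isotropy groups
of the spherical orbits in a $G$-variety fall into finitely many conjugacy
classes.

\begin{prop}\label{rigid}
Let $\sigma$ be rigid, and let $\theta,\theta'\in\Theta_\sigma$. Then
$\theta^k/\theta'^{\,l}$ is constant for some positive integers $k,l$.
\end{prop}

\begin{proof}
Choose $\eta\in\Hom(\Lambda,\Z)$ vanishing on $\sigma$ and negative on the
other spherical roots. Grade $R[u]$ by giving degree $0$ to the $u_\gamma$,
and degree $\la\mu,\eta\ra$ to the elements of $R$ of weight $\mu$. Since
$\eta\in\cV_0$, the valuation $\nu_\eta$ is invariant. It assigns to an
element of $R[u]$ the lowest degree of its components.

Let $A'$ be the associated graded $G$-algebra of $A$ for this valuation. We
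identify it with the subalgebra of $R[u]$ spanned by the lowest components of
the elements of $A$. By complete reducibility $A'^U=A^U$, so $A'$ is finitely
generated. Put $X'=\Spec A'$.

We have $A'_s=R[u]$, with the same action of $B$ as before. An element of
$\fg$ now acts through the degree zero component of the original derivation.
Thus $E$, $u_\gamma$ and $\pi$ are the same for $X'$ as for $X$. The
$D_\gamma$ and $c_{\gamma\delta}$ are retained if their weight is orthogonal
to $\eta$, and are replaced by $0$ otherwise. By Lemma~\ref{facets}, the set
$\Theta$ for $X'$ is $\Theta_\sigma$.

No moving root of $X$ is proportional to $\sigma$, so $X'$ has no moving
roots. Hence every $B$-invariant rational function on $X'$ is killed by all
the $e_{-\alpha}$, and is $G$-invariant. By Rosenlicht's theorem, the general
$G$-orbits in $X'$ are spherical.

By the theorem of Alexeev and Brion, there are a spherical subgroup $H$ and a
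component $S$ of the fixed locus $X'^H$ such that $G/H\times S\to X'$ is
dominant. View $A'$ as a subalgebra of $\C[G/H]\otimes\C[S]$, and let
$F=\C(G/H)$. An eigenfunction in $F$ is determined by its weight up to a
scalar. So every $h\in E$ is the product of an element of $F$ and a
$G$-invariant function from $\C(S)$. It follows that, for the action on $X'$,
the functions
\[
e_{-\gamma}h/h,\qquad u_\delta,\qquad e_{-\gamma}u_\delta
\]
all lie in $F$.

The ring $F\cap K^U[u]$ contains the $u_\delta$ and is stable under the
$e_\delta$, $\delta\in\Phi$. Hence it is stable under the
$\partial/\partial u_\delta$, and under $\pi$ by \eqref{taylor}. Therefore
$\Theta_\sigma\subset F$. For suitable $k,l>0$ the function
$\theta^k/\theta'^{\,l}$ has weight zero, and so lies in $F^B=\C$.
\end{proof}

\subsection{Orders of derivations}

\begin{lemma}\label{order}
Let $v\ne0$ be a valuation of a function field $M'$, and let $D$ be a
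derivation of $M'$. Let $\tau$ be a uniformizer, and let $z_1,\dots,z_k$ be
units whose residues form a transcendence basis of the residue field. Then
\[
\min_{f\ne0}v(Df/f)=\min\{v(D\tau/\tau),v(Dz_1),\dots,v(Dz_k)\}.
\]
The minimum is unchanged if $f$ is restricted to a subfield $M\supset\C$ over
which $M'$ is finite.
\end{lemma}

\begin{proof}
The forms $d\tau,dz_1,\dots,dz_k$ are a basis of the differentials of the
valuation ring. So the module spanned by all $df/f$ has the basis
$d\tau/\tau,dz_1,\dots,dz_k$. This gives the formula.

The $z_i$ may be chosen in $M$. If $t\in M$ is a uniformizer for $v|_M$, then
the coefficient of $d\tau/\tau$ in $dt/t$ is congruent modulo $\tau$ to the
ramification index, and is a unit. Hence $dt/t,dz_1,\dots,dz_k$ is also a
basis.
\end{proof}

\subsection{Moving roots}
If $\sigma$ is proportional to a simple root $\alpha$, then $\Theta_\sigma$
consists of the nonzero functions among $c_{\alpha\alpha}$ and the
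$D_\alpha h/h$, $h\in E$.

\begin{prop}\label{moving}
Let $\alpha$ be a moving root, and assume that
$\varphi(e_{-\alpha}h)\ge\varphi(h)$ for all $h\in K^B$. Then
$\varphi(D_\alpha h)\ge\varphi(h)$ for all $h\in E$, and
$\varphi(c_{\alpha\alpha})\ge0$.
\end{prop}

\begin{proof}
Write $D=D_\alpha$, $u=u_\alpha$, $c=c_{\alpha\alpha}$, and let $v$ be the
restriction of $\nu_\varphi$ to $K^U$. We may assume $v\ne0$.

Let $K_\alpha$ be the field of invariants of the unipotent radical of
$P_\alpha$. The group $\SL(2)$ attached to $\alpha$ acts on $K_\alpha$, and
$K^U$ is the kernel of $e_\alpha$ in $K_\alpha$. Put
$F=K_\alpha^{\SL(2)}\subset K^U$. This field is $T$-stable. So it is the
function field of an affine $T$-variety, and is generated by $F\cap E$.

Choose $h_0\in K^B$ with $e_{-\alpha}h_0\ne0$. The derivations $e_{-\alpha}$
and $\alpha^\vee$ vanish on $F$, while $\alpha^\vee h_0=0$ and
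$\alpha^\vee s=ms\ne0$. Hence $h_0$ and $s$ are algebraically independent over
$F$. Further, $u\in K_\alpha$ is transcendental over $K^U$. On the other hand,
the transcendence degree of $K_\alpha$ over $F$ is at most $\dim\SL(2)=3$. We
conclude that $K^U$ is finite over $F(h_0,s)$, and that $\SL(2)$ acts on a
model of $K_\alpha$ with finite general stabilizers.

Let $E_1\subset E$ be the subgroup generated by $(K^B)^\times$, $F\cap E$ and
$s$. By \eqref{simple}, $D$ kills $F$ and $s$. Together with the hypothesis,
this gives $v(Dh)\ge v(h)$ for $h\in E_1$. A sum of elements of $E_1$ of the
same weight lies in $E_1\cup\{0\}$, and the value of $v$ on a sum of
eigenfunctions of distinct weights is the minimum of their values. So the
inequality holds on the ring spanned by $E_1$, and on its fraction field.
That field contains $F(h_0,s)$. By Lemma~\ref{order}, $D$ is logarithmic on
$K^U$. This is the first assertion.

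Since the stabilizers are finite, a general subvariety $S$ of codimension
three in the model of $K_\alpha$ gives a generically finite equivariant map
from $\SL(2)\times S$ onto a dense subset. So $K_\alpha$ has a finite
$\SL(2)$-equivariant extension containing a copy of the standard
representation. A highest weight vector $y$ of this copy satisfies
\[
e_\alpha y=0,\qquad\alpha^\vee y=y,\qquad e_{-\alpha}^2y=0 .
\]
The minimal polynomial of $y$ over $K_\alpha$ is killed by $e_\alpha$, so $y$
is algebraic over $K^U$. The unique extension of $D$ to $K^U(y)$ is still
given by \eqref{simple}. Now $Dy=e_{-\alpha}y-uy/m$ has
$\alpha^\vee$-weight $-1$, and therefore
\[
D^2y=e_{-\alpha}(Dy)+\frac um\,Dy
=-\frac ym\Big(e_{-\alpha}u+\frac{u^2}m\Big)=-\frac cm\,y .
\]
Extend $v$ to $K^U(y)$. By Lemma~\ref{order}, $D$ remains logarithmic. Hence
$v(c)=v(D^2y)-v(y)\ge0$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{main}}
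For each rigid root $\sigma$, choose any $\theta_\sigma\in\Theta_\sigma$. By
Proposition~\ref{criterion}, conditions (a) and (b) are necessary, and the
invariant extension is unique. Conversely, if (a) and (b) hold, then
Propositions~\ref{rigid} and~\ref{moving} show that $\varphi$ is nonnegative
on every $\Theta_\sigma$. By Lemma~\ref{facets}, $\varphi$ is admissible.
\qed

\section{Marker germs and boundaries of orbits}\label{germs}

\subsection{The invariant valuations of a group}\label{group}
Let $G$ act on $K=\C(G)$ by $(gf)(x)=f(xg)$. Then $K^B=\C(G/B)$, and
$\Lambda$ is the character lattice of $T$. The eigenfunctions of weight $\mu$
are the nonzero rational sections of a line bundle $L_\mu$ on $G/B$.

For such a section $f$ and a valuation $w$ of $G/B$, define $w(f)$ using a
generator of $L_\mu$ at the center of $w$. The graded valuations are then the
pairs $(w,\xi)$, with $\xi$ a rational coweight:
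\[
\varphi(f)=w(f)+\la\mu,\xi\ra .
\]
For a simple root $\alpha$, let $\partial_\alpha$ generate the relative
tangent bundle of $G/B\to G/P_\alpha$ at the center of $w$, and put
\[
a_\alpha(w)=\max_{h\ne0}\big(w(h)-w(\partial_\alpha h)\big).
\]

After a left translation, the center of $w$ meets the big cell
$U^-\subset G/B$. Suppose $w$ is integer valued. By completing, we obtain an
embedding $\C(G/B)\subset\kappa((t))$ for which $\ord_t$ restricts to $w$,
where $\kappa$ is the residue field of $w$. This embedding is a germ
$u(t)\in U^-(\kappa[[t]])$. One may think of it as a family of germs of flags,
with parameters in a model of $\kappa$.

\begin{theorem}\label{groupthm}
The invariant valuations of $\C(G)$ correspond bijectively to the pairs
$(w,\xi)$ such that
\begin{equation}\label{ineq}
-\la\alpha,\xi\ra\ge a_\alpha(w)\quad\text{for every simple root }\alpha .
\end{equation}
If $w$ and $\xi$ are integral, the corresponding valuation is
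\[
\nu(f)=\ord_t f\big(u(t)\,t^\xi g\big),
\]
where $g$ is the generic point of $G$ over $\kappa$.
\end{theorem}

In particular, if $\nu=\ord_D$, then the germs $u(t)t^\xi$ meet $D$
transversally, and the orbits of their centers fill a dense subset of $D$. So
they are marker germs in the sense of \cite[\S2.3]{AF}.

\begin{proof}
On the big cell, $L_\mu$ is generated by the function $f_\mu$ with
$f_\mu(ub)=\mu(b)$ for $u\in U^-$, $b\in B$. For $\beta>0$, let
$\partial_\beta$ be the left-invariant vector field on $U^-$ defined by
$e_{-\beta}$. For simple roots this agrees with the notation above. If
$h\in K^B$, then $e_{-\alpha}h=f_{-\alpha}\,\partial_\alpha h$. So every
simple root is moving, there are no rigid roots, and condition (a) of
Theorem~\ref{main} becomes \eqref{ineq}.

The formula for $\nu$ defines a $G$-invariant discrete valuation. The
uniqueness argument in Proposition~\ref{criterion} uses nothing more, so it
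suffices to evaluate the formula on $f=hf_\mu$ with $h\in\C[U^-]$. Write
$g=\exp(\sum_{\beta>0}x_\beta e_{-\beta})\,b$ with $b\in B$. Then
\[
f\big(u(t)t^\xi g\big)=t^{\la\mu,\xi\ra}\mu(b)\cdot
\Big(\exp\big(\textstyle\sum_\beta x_\beta t^{-\la\beta,\xi\ra}
\partial_\beta\big)h\Big)(u(t)).
\]
Each $\partial_\beta$ is a multiple of an iterated bracket of the simple ones.
So \eqref{ineq} gives $w(\partial_\beta h)\ge w(h)+\la\beta,\xi\ra$ for all
$h$ and all $\beta>0$. In the last factor above, the coefficient of every
monomial in the $x_\beta$ therefore has order at least $w(h)$, and the
constant coefficient has order exactly $w(h)$. Thus
$\nu(f)=w(h)+\la\mu,\xi\ra$.
\end{proof}

\subsection{The projective normal cone}
For $G=\PGL(n+1)$ and $\xi=(0,b_1,\dots,b_n)$, we have
$-\la\alpha_i,\xi\ra=b_i-b_{i-1}$. So Theorem~\ref{groupthm} gives all of
Theorem~\ref{intro} except its last assertion, which we now prove.

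Let $F$ be a nonzero form of degree $d$. Let $\widetilde{\Pbb}$ be the closure
of the graph of the map $x\mapsto F\circ x$, from the projective space of
matrices to that of forms. The PNC is the preimage in $\widetilde{\Pbb}$ of
the base scheme of this map.

\begin{prop}
Let $D$ be a prime divisor on the normalization of $\widetilde{\Pbb}$, lying
over a component of the PNC. Then its pair $(w,\xi)$ satisfies
$-\la\alpha,\xi\ra=a_\alpha(w)$ for every simple root $\alpha$.
\end{prop}

\begin{proof}
Let $\mathcal A$ be the bihomogeneous coordinate ring of $\widetilde{\Pbb}$,
with its action of $\mathrm{GL}(n+1)$. The eigenvectors of bidegree $(1,0)$
are the linear forms in the first column of $x$. Choose one, $p$, that does
not vanish identically on the center of $w$. The part of bidegree $(0,1)$ is
irreducible, and its eigenvector $q$ is the value of $F$ on the first column.

Let $\nu$ be any invariant valuation lying over $w$. By Lemma~\ref{shift}, the
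$f\in\mathcal A_{1,0}$ with $\nu(f/p)\ge0$ form a submodule. It contains all
the eigenvectors, so it is all of $\mathcal A_{1,0}$. The same holds for $q$
and $\mathcal A_{0,1}$. Hence the center of $\nu$ meets the chart $pq\ne0$,
in which the PNC has equation $q/p^d$. For $\nu=\ord_D$ we get $w(q/p^d)>0$,
so $w\ne0$.

The ideal of the center of $\nu$ is a submodule of $\mathcal A$, and is
determined by its eigenvectors. An eigenvector $f$ of bidegree $(k,l)$ belongs
to it exactly when $\nu(f/p^kq^l)>0$. This quantity is an affine function of
$\nu\in\cV_w$, and it is nonnegative. So it vanishes either everywhere or
nowhere on the relative interior of any face of $\cV_w$. Therefore the center
is constant on the relative interior of each face.

Only finitely many valuations, up to scaling, are centered at a given divisor
of $\widetilde{\Pbb}$. Since $w\ne0$, no two elements of $\cV_w$ are
proportional. So the face containing $\ord_D$ in its relative interior is a
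point, namely the vertex of $\cV_w$.
\end{proof}

\subsection{Limits along one-parameter subgroups}
We return to an arbitrary $G$. Let $2\rho$ be the sum of the positive roots,
and let $a(w)$ be the usual log discrepancy of $w$ over $G/B$, with $a(0)=0$.
The next result tells which divisors are marked by a single one-parameter
subgroup.

\begin{prop}\label{onePS}
Let $D$ be a $G$-stable prime divisor on a $G$-model of $\C(G)$, with
$\ord_D=(w,\xi)$. Then $a(w)\le-\la2\rho,\xi\ra$. Equality holds if and only
if there are $x\in G$ and a one-parameter subgroup $\chi:\C^*\to G$ such that
the orbit of $\lim_{t\to0}x\chi(t)$ is dense in $D$.
\end{prop}

\begin{proof}
On $U^-\times T\times U$, an invariant volume form $\omega$ of $G$ is
$f_{2\rho}$ times the product of the invariant forms of the three factors.
Apply Proposition~\ref{criterion} with $s=f_\lambda$, for $\lambda$ regular
dominant. The $u_\gamma$ are then coordinates on $U$, so $\ord_D$ is the
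monomial extension of $w$ with weights $\xi$ on $T$ and $0$ on $U$. Therefore
\[
1+\ord_D\omega=a(w)+\la2\rho,\xi\ra .
\]
On the other hand, $\omega^{-1}$ is the wedge of a basis of $\fg$, and these
vector fields are tangent to $D$. Hence $\ord_D\omega\le-1$. Equality holds
exactly when $\fg$ spans the logarithmic tangent space at a general point
$y\in D$. This means that the orbit of $y$ is open in $D$, and that the
identity component of its one-dimensional stabilizer acts nontrivially on the
normal line.

In that case the identity component is $\C^*$. Linearizing its action near
$y$, we find a $\C^*$-stable curve through $y$ transversal to $D$, which gives
$x$ and $\chi$. Conversely, suppose $y=\lim x\chi(t)$ has dense orbit in $D$.
Then $\chi$ fixes $y$. A $\chi$-homogeneous local equation of $D$ is nonzero
along $x\chi(t)$ and tends to $0$. So $\chi$ acts nontrivially on the normal
line.
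\end{proof}

\begin{example}\label{five}
For $\PGL(3)$, let $(y,z,p)$ be the flag formed by the point $(1:y:z)$ and the
line of slope $p$ through it. The two rulings are given by
$\partial_1=\partial_y+p\,\partial_z$ and $\partial_2=\partial_p$.

Let $z=f(y)$ be an algebraic branch. Let $w$ be the monomial valuation with
weights $(a,c,c-b)$ on
\[
y,\qquad z-f(y),\qquad p-f'(y).
\]
By Lemma~\ref{order}, we may compute in a finite extension containing $f$. The
field $\partial_1$ sends these three functions to $1$, $p-f'$, $-f''$, and
$\partial_2$ sends them to $0$, $0$, $1$. Hence
\[
a_1(w)=\max\{a,\ b,\ c-b-w(f'')\},\qquad a_2(w)=c-b .
\]
Suppose $a>0$ and $f$ has order $\lambda_0>1$, so that
$w(f'')=a(\lambda_0-2)$. Then $(w,\xi)$ with $\xi=(0,b,c)$ is admissible
exactly when $a\le b$ and
\[
\frac ca\le\lambda_0+2\Big(\frac ba-1\Big).
\]
This is the inequality found in \cite[Prop.~4.1]{AF}. The five types of marker
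germs are the following cases.
\[
\begin{array}{c|c|l}
\text{type}&(a,b,c)&f\\ \hline
\mathrm{I}&(0,0,1)&0\\
\mathrm{II}&(0,1,2)&\text{a nonlinear component}\\
\mathrm{III}&(1,1,1)&0\\
\mathrm{IV}&a=b<c&0\\
\mathrm{V}&a<b,\ c=2b+a(\lambda_0-2)&\text{a truncated Puiseux series}
\end{array}
\]
In each case $a_1(w)=b$, as Theorem~\ref{intro} requires. Further,
$-\la2\rho,\xi\ra-a(w)=2c-(a+2c-b)=b-a$. So Proposition~\ref{onePS} singles
out types I, III and~IV.
\end{example}

\section{Classification of normal affine models}\label{class}

\subsection{Polyhedral divisors}
Let $K$ be the function field of an affine $G$-variety. Fix a splitting
$\mu\mapsto f_\mu$ of $E\to\Lambda$. Graded valuations are then pairs
$(w,\xi)$, with $\varphi(f_\mu)=\la\mu,\xi\ra$.

We recall the description of torus actions in \cite{AH}. Let $Y$ be a normal
model of $K^B$, projective over an affine variety, and let
$\delta\subset\Hom(\Lambda,\Q)$ be a pointed polyhedral cone. A {\em polyhedral
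divisor} $\fD$ assigns to each prime divisor $C\subset Y$ a polyhedron
$\Delta_C$ with recession cone $\delta$, such that $\Delta_C=\delta$ for
almost all $C$. For $\mu\in\delta^\vee$ put
\[
\fD(\mu)=\sum_C\min\la\mu,\Delta_C\ra\,C .
\]
One calls $\fD$ {\em proper} if these divisors are $\Q$-Cartier and semiample,
and big for $\mu$ in the interior of $\delta^\vee$. By
\cite[Thms.~3.1, 3.4]{AH}, the coordinate rings of the normal affine
$T$-models of $K^U$ are exactly the algebras
\[
R(\fD)=\bigoplus_{\mu\in\delta^\vee\cap\Lambda}H^0(Y,\fD(\mu))\,f_\mu ,
\qquad\fD\text{ proper}.
\]

By \cite[\S3.2]{PS}, the graded valuations of the $T$-stable prime divisors of
$\Spec R(\fD)$ are, up to scaling, the following {\em essential pairs:}
\begin{itemize}
\item $(\ord_C,v)$, where $v$ is a vertex of $\Delta_C$ such that
$\fD(\mu)|_C$ is big for $\mu$ in the interior of $(\Delta_C-v)^\vee$;
\item $(0,v)$, where $v$ spans an extremal ray of $\delta$ such that
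$\fD(\mu)$ is big for $\mu$ in the relative interior of
$\delta^\vee\cap v^\perp$.
\end{itemize}

\subsection{Arbitrary actions}
A {\em color} is a $B$-stable prime divisor that is not $G$-stable. Any two
$G$-models share a $G$-stable open set, so they have the same colors. The
order along a color restricts to a graded valuation.

\begin{theorem}\label{classif}
The map $\Spec A\mapsto A^U$ is a bijection from the normal affine $G$-models
of $K$ to the algebras $R(\fD)$, with $\fD$ proper, such that
\begin{itemize}
\item[(i)] no element of $R(\fD)$ has a pole along a color;
\item[(ii)] each essential pair of $\fD$ either is a positive multiple of the
graded valuation of a color, or satisfies {\rm(a)} and {\rm(b)} of
Theorem~\ref{main}.
\end{itemize}
The algebra $A$ is the span of the $G$-translates of $R(\fD)$.
\end{theorem}

\begin{proof}
Let $\Spec A$ be a normal affine $G$-model. Then $A^U$ is normal and finitely
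generated, with fraction field $K^U$, so it is of the form $R(\fD)$. Its
translates span $A$, and (i) is clear.

The ring $A^U$ is the intersection of $K^U$ with the valuation rings of the
prime divisors of $\Spec A$. A defining family of discrete valuation rings for
a Krull ring contains all its localizations at primes of height one
\cite[Thm.~12.3]{Ma}. So the valuation of a $T$-stable prime divisor of
$\Spec A^U$ is proportional to the restriction of $\ord_D$, for some prime
divisor $D\subset\Spec A$. The ideal of a $T$-stable divisor contains an
eigenfunction. This function vanishes on $D$, so $D$ is $B$-stable. Thus $D$
is a color or is $G$-stable, and (ii) follows from Theorem~\ref{main}.

Conversely, assume (i) and (ii). By Theorem~\ref{main}, the essential pairs
satisfying (a) and (b) extend to a set $\mathcal W$ of invariant valuations.
Fix one normal affine $G$-model $\Spec A_0$. Let $\mathcal O\subset K$ be the
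ring of functions that are regular on some $G$-stable dense open subset of
it. This is an integrally closed rational $G$-algebra, and so is
\[
A=\{f\in\mathcal O:\nu(f)\ge0\text{ for all }\nu\in\mathcal W\}.
\]

An eigenfunction lies in $\mathcal O$ exactly when it has no pole along a
color. Hence $R(\fD)\subset A^U$ by (i). By (ii), an eigenfunction in $A$ has
no pole along any $T$-stable divisor of $\Spec R(\fD)$, so it lies in
$R(\fD)$. Thus $A^U=R(\fD)$, and in particular $A$ is finitely generated.

It remains to see that $A$ has fraction field $K$. Let $s$ be the product of a
set of homogeneous generators of $R(\fD)$. Their weights are dominant and
generate $\Lambda$. So \S\ref{coord} applies, with this $s$, to the algebra
generated by $A$ and $A_0$. It shows that $K$ is generated by $K^U$ and the
functions $e_{-\gamma}s/s$. All of these lie in the fraction field of~$A$.
\end{proof}

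For the function field of a quasi-affine homogeneous space, this lists all
normal affine orbit closures with that open orbit. Applied to $G\times\C^*$,
it also describes polarized projective models, through their section rings.

\subsection{Embeddings of the group}
For $K=\C(G)$, all the data can be read on the flag variety. We use the
coordinates $(w,\xi)$ of \S\ref{group}. Accordingly, for a projective
birational morphism $\varpi:Y\to G/B$ with $Y$ normal, we now write
\[
\fD(\mu)=\varpi^*L_\mu+\sum_C\min\la\mu,\Delta_C\ra\,C .
\]
This only translates the polyhedra of the previous description.

\begin{corol}\label{embed}
The normal affine varieties with a $G$-action and an open orbit identified
with $G$ are exactly the spectra of the spans, in $\C[G]$, of the right
translates of $\bigoplus_\mu H^0(Y,\fD(\mu))$, where $\fD$ is proper and
\begin{itemize}
\item $0\in\Delta_C$ whenever $C$ is not $\varpi$-exceptional;
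\item $v$ is antidominant for each essential pair $(0,v)$;
\item $-\la\alpha,v\ra\ge a_\alpha(\ord_C)$ for each simple root $\alpha$ and
each essential pair $(\ord_C,v)$, unless $v=0$ and $C$ is not
$\varpi$-exceptional.
\end{itemize}
\end{corol}

\begin{proof}
The colors are the preimages of the prime divisors $C$ of $G/B$, and their
graded valuations are the pairs $(\ord_C,0)$. Condition (i) of
Theorem~\ref{classif} forces $H^0(Y,\mathcal O_Y)=\C$. So $Y$ is projective,
and after pulling back $\fD$ we may assume that $Y$ maps to $G/B$.

By semiampleness, (i) then says that $\min\la\mu,\Delta_C\ra\le0$ for every
non-exceptional $C$ and every $\mu\in\delta^\vee$. This means that
$0\in\Delta_C$. By Theorem~\ref{groupthm}, (ii) is equivalent to the other two
conditions.
\end{proof}

\begin{example}
For $G=\SL(2)$ we have $Y=\Pbb^1$, and $a_\alpha(\ord_C)=1$ for every point
$C$. Identify a coweight with its value on the fundamental weight, so that
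$\Delta_C=[v_C,\infty)$. Properness means that $\sum v_C>-1$. Every vertex is
essential, and the ray is not.

Corollary~\ref{embed} requires each $v_C$ to be either $0$ or at most $-1/2$.
So at most one $v_C$ is nonzero, and it has the form $-1/(1+h)$ with $h$
rational and $0<h\le1$. This is Popov's classification \cite{Po} of the normal
affine embeddings of $\SL(2)$ by their height~$h$.
\end{example}

\end{document}
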